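\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,a4}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cY{{\mathcal Y}}
\def\cF{{\mathcal F}}
\def\1{{\bf 1}}
\def\half{{\textstyle\frac12}}
\def\pf{\noindent {\bf Proof: \,}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{center}
{\Large {\bf A Classification of Unitary $N=1$ Vertex Operator
Superalgebras of Central Charge $\frac32$}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a simple unitary $N=1$ vertex operator superalgebra of
central charge $\frac32$ is a rank one lattice or Heisenberg algebra
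tensored with a free fermion, the fixed points of such an algebra under an
involution, or the fixed points of three free fermions under $A_4$, $S_4$,
$A_5$ or $SO(3)$. We assume no rationality, $C_2$-cofiniteness, finite
generation or spectrum condition. 2020MSC: 17B69, 81T40
\end{abstract}

\section{Introduction}

Unitary chiral theories with $N=1$ supersymmetry and central charge
$c<\frac32$ are classified in \cite{CKL} as conformal nets and in
\cite{CGGH} as vertex operator superalgebras. In that range the
Neveu--Schwarz algebra is rational. This paper settles the first case in
which it is not: we determine all simple unitary $N=1$ vertex operator
superalgebras with $c=\frac32$ (Theorem \ref{mt}). There are two infinite
families and four exceptions. These are the chiral algebras suggested by the
list of superconformal field theories of Dixon, Ginsparg and Harvey
\cite{DGH}.

The problem is parallel to the classification at $c=1$. Strongly rational
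vertex operator algebras with $c=1$ and no module of negative weight have
recently been classified in \cite{GR} and \cite{XS}. Gannon and Rayhaun
\cite{GR} also announce the corresponding rational classification for $N=1$
and $c=\frac32$. Their method starts from the modular invariance of
characters, which is unavailable without a finiteness assumption. Xu's
classification of conformal nets with $c=1$ \cite{X} needs no rationality.
It assumes instead a \emph{spectrum condition}, namely that a degenerate
Virasoro module other than the vacuum occurs; see \cite{CGG} for vertex
operator algebras. At $c=\frac32$ we prove the spectrum condition, and this
is the main part of the work.

Our plan is taken from the characterization of
$L(\frac12,0)\otimes L(\frac12,0)$ by Dong and Jiang \cite{DJ}. To exclude a
hypothetical algebra, they construct a highest weight vector inside a product
of two highest weight vectors, and show that its weight is forbidden by the
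fusion rules of the Virasoro algebra with $c=1$. Their vector comes from a
nilpotent element, and their fusion rule involves a degenerate module. We
have neither, so both steps need a new argument.

For the fusion rule, we show that unitarity restricts products of
\emph{non-degenerate} modules. If modules of weights $p^2,q^2,\sigma^2$ for a
$c=1$ Virasoro vector couple in any unitary vertex operator superalgebra, then
there are three matrices in $SU(2)$ with eigenvalues $e^{\pm2\pi ip}$,
$e^{\pm2\pi iq}$, $e^{\pm2\pi i\sigma}$ and product $1$ (Theorem
\ref{triangle}). The proof uses Verlinde loop operators. These were introduced
for Virasoro blocks in \cite{AGGTV}, \cite{DGOT} and related to
isomonodromy at $c=1$ in \cite{ILT}. The fusion of these modules was studied
in \cite{RT}, and a condition of the same shape appears in the model of
\cite{RW}. For the highest weight vector, we reduce modulo a prime $\ell$.
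A four-point function is rational, so it has no denominator $\ell$ when $\ell$
is large, whereas its vacuum part does. This forces a highest weight vector
of weight $\ell+\frac12$. Since $\sqrt{\ell/2}$ is equidistributed modulo $1$,
some of these weights are forbidden.

Section 2 contains definitions and examples. In Section 3 we determine the
degenerate part of an algebra, and classify the algebras having a highest
weight vector of weight $2$. The fusion rule is proved in Section 4 and the
highest weight vectors are produced in Section 5. Section 6 combines the two
to prove the main theorem.

\section{Preliminaries}

A vertex operator superalgebra $V=\bigoplus_{k\in\frac12\Z}V_k$ has finite
dimensional weight spaces, and $V_k$ has parity $2k$. We write
$Y(a,z)=\sum a_{(k)}z^{-k-1}$ and $Y(\omega,z)=\sum L_mz^{-m-2}$.

\begin{definition}
An $N=1$ vertex operator superalgebra is one with a vector $\tau\in V_{3/2}$
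whose modes $G_r=\tau_{(r+1/2)}$ satisfy
$$[L_m,G_r]=(\tfrac m2-r)G_{m+r},\qquad
\{G_r,G_s\}=2L_{r+s}+\tfrac c3(r^2-\tfrac14)\delta_{r+s,0}.$$
Isomorphisms are required to preserve $\tau$.
\end{definition}

\begin{definition}[\cite{AL}, \cite{CGH}]
$V$ is unitary if it has a positive definite Hermitian form $\langle\,,\rangle$
with $\langle\1,\1\rangle=1$ and an antilinear involutive automorphism $\theta$
such that the bilinear form $(u,v)=\langle\theta u,v\rangle$ is symmetric and
$$(Y(a,z)u,v)=(u,Y(e^{zL_1}(-1)^{L_0+2L_0^2}z^{-2L_0}a,z^{-1})v).$$
In the $N=1$ case we also require $\theta\tau=\tau$.
\end{definition}

The adjoints of $L_m$ and $G_r$ are then $L_{-m}$ and $G_{-r}$ for both forms.
A unitary $V$ has no negative weights, and it is simple if and only if
$V_0=\C\1$.

Let $F$ be the free fermion algebra, generated by $\phi$ with
$\{\phi_r,\phi_s\}=\delta_{r+s,0}$. Let $M(1)$ be the Heisenberg algebra,
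generated by $J$ with $[J_m,J_k]=m\delta_{m+k,0}$. For a positive integer $n$
put
$$V(n)=V_{\Z\sqrt n}\otimes F,\qquad V(\infty)=M(1)\otimes F,\qquad
\tau=J_{-1}\phi_{-1/2}\1,$$
where $V_{\Z\sqrt n}$ is the lattice superalgebra. Denote by $V(n)^+$ the fixed
points of the involution $J\mapsto-J$, $\phi\mapsto-\phi$,
$e^{\pm\sqrt n}\mapsto e^{\mp\sqrt n}$.

The algebra $V(1)$ is the algebra $F^3$ of three fermions
$\psi^1,\psi^2,\psi^3=\phi$. It has currents
$J^a=-\frac i2\sum\epsilon_{abc}\psi^b_{-1/2}\psi^c_{-1/2}\1$ with $J^3=J$, and
\begin{equation}\label{cur}
[J^a_m,J^b_k]=i\sum_c\epsilon_{abc}J^c_{m+k}+m\delta_{ab}\delta_{m+k,0},\qquad
[J^a_m,\psi^b_r]=i\sum_c\epsilon_{abc}\psi^c_{m+r}.
\end{equation}
The group $K=SO_3(\C)$ acts on $F^3$ and fixes $\tau$. We have
$(F^3)^{SO(2)}=V(\infty)$ and $(F^3)^{O(2)}=V(\infty)^+$. The algebras $V(n)$,
$V(n)^+$, and $(F^3)^H$ for closed $H\subset SO(3)$, are simple unitary $N=1$
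algebras with $c=\frac32$.

\begin{lem}\label{lattice}
Let $W$ be a simple vertex operator superalgebra with no negative weights and
$W_0=\C\1$, containing $M(1)$ with the same conformal vector. Then $W$ is $M(1)$
or $V_{\Z\sqrt n}$, and all automorphisms with $J\mapsto-J$ are conjugate under
automorphisms fixing $J$.
\end{lem}

\pf We have $W=M(1)\otimes\Omega_W$, and $L_0=J_0^2/2$ on the vacuum space
$\Omega_W$. Since $L_0$ is semisimple and $W_0=\C\1$, the operator $J_0$ is
semisimple and its kernel in $\Omega_W$ is $\C\1$. By simplicity its eigenvalues
form a group, each occurs once in $\Omega_W$, and $W$ is the corresponding
lattice algebra. This is the argument of \cite{LX} and \cite{DM1}, which is
insensitive to parity. The squares of the nonzero eigenvalues are positive
integers, so the group is $0$ or $\Z\sqrt n$. An automorphism with $J\mapsto-J$
is determined by the image of $e^{\sqrt n}$, a multiple of $e^{-\sqrt n}$.
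Conjugation by $\exp(sJ_0)$ rescales this multiple arbitrarily. \qed

\begin{lem}\label{primes}
Let $n$ be a positive integer which is not a square, and let $\varepsilon>0$.
There are infinitely many primes $\ell$ with $(\frac n\ell)=-1$ such that
$\frac12\sqrt{2\ell+1}$ is within $\varepsilon$ of an integer.
\end{lem}

\pf By \cite[Theorem 2.1]{BKMST}, the sequence $\alpha\sqrt\ell+\beta\ell$,
indexed by the primes, is equidistributed modulo $1$ for real $\alpha\ne0$ and
$\beta$. Taking $\alpha\in\Z/\sqrt2$ and $\beta\in\Z/4n$, Weyl's criterion shows
that $\sqrt{\ell/2}$ is equidistributed along each reduced residue class modulo
$4n$. The condition $(\frac n\ell)=-1$ holds on one such class, and
$\frac12\sqrt{2\ell+1}-\sqrt{\ell/2}\to0$. \qed

\section{The Neveu--Schwarz algebra and its extensions}

For an integer $m\geq0$, let $M_m$ be the Verma module for the Neveu--Schwarz
algebra with $c=\frac32$ and highest weight $m/2$, and let $N_m$ be its
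irreducible quotient. A vector of weight $k$ has parity $2k$. Let $E_j$ be the
irreducible $K$-module of dimension $2j+1$.

\begin{prop}\label{ns}
(1) For $c=\frac32$ and highest weight $h$, the determinant of the contravariant
form at level $k/2$, in a monomial basis, is
$$d_k\prod_{r,s\geq1,\ r-s\in2\Z,\ rs\leq k}
\Big(h-\frac{(r-s)^2}8\Big)^{D(k-rs)}.$$
Here $D(k)$ is the dimension of level $k/2$, and $d_k$ is an integer whose odd
prime factors are at most $k/2$.

(2) $F^3=\bigoplus_{j\geq0}E_j\otimes N_{j^2}$. In particular $(F^3)^K=N_0$.

(3) The space of even intertwining operators of type
$\binom{N_m}{N_{i^2}\,N_{j^2}}$ is one dimensional if $m=k^2$ with
$|i-j|\leq k\leq i+j$, and is zero otherwise. The nonzero ones all occur in
$F^3$.
\end{prop}

\pf The formula in (1) is in \cite{KW}. The number $d_k$ is the product of the
leading coefficients in $h$ of the diagonal entries. These are products of
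factors $2$, $2i$ and $i!$ with $i\leq k/2$. Parts (2) and (3) are in \cite{Mi}
and \cite{CMOY}.

We recall why (3) holds, by the root count used for the Virasoro algebra in
\cite{DJ}. Let $i\leq j$, and let $w,w',w''$ be highest weight vectors of
$N_{i^2},N_{j^2},N_m$. An even intertwining operator is determined by
$(w'',\cY(w,1)w')$ if $i+j+m$ is even, and by $(w'',\cY(G_{-1/2}w,1)w')$
otherwise. The module $M_{i^2}$ has a singular vector with leading term
$G_{-1/2}^{2i+1}$ \cite{As}. Its vanishing gives a polynomial equation for $m$,
of degree $i+1$ in the first case and $i$ in the second. By
\cite[Lemma 2.2]{DM2}, every summand $E_k$ of $E_i\otimes E_j$ occurs in the
product in $F^3$. This supplies $i+1$, respectively $i$, distinct roots $k^2$,
so there are no others. \qed

\medskip
From here on $V$ is a simple unitary $N=1$ vertex operator superalgebra with
$c=\frac32$. Let $P_m\subset V_{m/2}$ be the space of highest weight vectors for
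the Neveu--Schwarz algebra. Unitarity gives an orthogonal decomposition
$$V=\bigoplus_{m\geq0}P_m\otimes N_m,\qquad P_0=\C\1.$$
We call $U=\bigoplus_jP_{j^2}\otimes N_{j^2}$ the degenerate part of $V$. The
next result is the analogue of a known step at $c=1$ (\cite{X}, \cite{CGG}).

\begin{prop}\label{deg}
$U$ is a subalgebra isomorphic to $(F^3)^H$ for a closed subgroup $H$ of
$SO(3)$. In particular $\dim P_{j^2}=\dim E_j^H$.
\end{prop}

\pf By Proposition \ref{ns}(3), $U$ is a subalgebra. It is simple, since
$U_0=\C\1$ and its invariant form is non-degenerate. Fix nonzero intertwining
operators $\cY_{ij}^k$. The vertex operators of $F^3$ and of $U$ are
$\sum\mu_{ij}^k\otimes\cY_{ij}^k$ and $\sum\nu_{ij}^k\otimes\cY_{ij}^k$. Here
$\mu_{ij}^k:E_i\otimes E_j\to E_k$ is a nonzero $K$-map and
$\nu_{ij}^k:P_{i^2}\otimes P_{j^2}\to P_{k^2}$ is linear.

For fixed outer indices, the composites $\mu(1\otimes\mu)$ and
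$\mu(\mu\otimes1)$ are two bases of
${\rm Hom}_K(E_i\otimes E_j\otimes E_k,E_l)$. Products of two $\cY$'s with
different intermediate modules are linearly independent, as one sees at the
lowest intermediate weight, and so are iterates. Associativity in $F^3$
therefore shows that products and iterates are related by the contragredient of
the transition matrix between the two bases. Associativity in $U$ then shows
that the composites of the $\nu$'s satisfy the same linear relations as those of
the $\mu$'s. In the same way, skew symmetry shows that the $\nu$'s have the same
symmetry as the $\mu$'s.

Let $\iota_{ij}^k:E_k\to E_i\otimes E_j$ be the equivariant section of
$\mu_{ij}^k$. It follows that $R=\bigoplus_jP_{j^2}\otimes E_j^*$, with product
$\sum\nu_{ij}^k\otimes(\iota_{ij}^k)^*$, is a commutative associative algebra
with a rational $K$-action, that $R^K=\C$, and that $U\cong(R\otimes F^3)^K$.
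A nonzero proper $K$-stable ideal of $R$ would give a nonzero proper ideal of
$U$, so there is none. Such an algebra is the coordinate ring of $K/H_\C$ for a
reductive subgroup $H_\C$ (\cite{Ma}, see also \cite{CGG}). After conjugation,
$H_\C$ is the complexification of a closed subgroup $H\subset SO(3)$. Evaluation
at the base point gives $(R\otimes F^3)^K\cong(F^3)^H$. \qed

\begin{prop}\label{weight2}
If $P_4\ne0$, then $V$ is isomorphic to $V(n)$ or $V(n)^+$ for some
$1\leq n\leq\infty$.
\end{prop}

\pf The group $H$ fixes a nonzero real traceless symmetric matrix, hence a line.
So we may assume $H\subset O(2)$, and $V$ contains $V(\infty)^+$. If
$V_{1/2}=P_1\ne0$, then $H$ fixes a vector and $V$ contains $V(\infty)$. In that
case the fermion splits off \cite{GS}, so $V=W\otimes F$, and Lemma
\ref{lattice} gives $V\cong V(n)$.

Assume $V_{1/2}=0$. The conformal vector $e$ of $F$ lies in $V(\infty)^+$, so by
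\cite{DMZ}
$$V=\bigoplus_{h=0,\frac12,\frac1{16}}W^h\otimes L(\half,h).$$
We claim that $W^{1/16}=0$. Put $\tau'=e_{(0)}\tau$ and $e'=\omega-e$. In
$V(\infty)^+$ we have $e_{(1)}\tau=\frac12\tau$, $\tau'_{(1)}\tau=2e-2e'$ and
$\tau'_{(0)}\tau=L_{-1}(2e-e')$. The commutator formula gives
$$[e_{(1)},G_{-1/2}]=\tau'_{(1)}+\half G_{-1/2},\qquad
\{\tau'_{(1)},G_{1/2}\}=-2e_{(1)}.$$
The summand $W^{1/16}\otimes L(\frac12,\frac1{16})$ is stable under all $G_r$ by
the fusion rules for $L(\frac12,0)$. Suppose that $w\ne0$ has the lowest weight
$k$ in it. Then $G_{1/2}w=0$, and $e_{(1)}$ acts as $\frac1{16}$ on both $w$ and
$G_{-1/2}w$. So $\tau'_{(1)}w=-\frac12G_{-1/2}w$. Applying $G_{1/2}$ gives
$-\frac18w=-kw$, which is impossible for $k\in\frac12\Z$. This proves the claim.

As in \cite{Y}, $W=W^0\oplus W^{1/2}$ is now a vertex operator superalgebra.
Indeed, the fusion rules among $L(\frac12,0)$ and $L(\frac12,\frac12)$ are at
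most $1$ and are realized in $F$. So there is a unique $Y_W$ with
$$Y(a\otimes x,z)(b\otimes y)=(-1)^{|x||b|}Y_W(a,z)b\otimes Y_F(x,z)y,$$
where $|b|$ is twice the weight of $b$. Locality of $Y_W$ follows from that of
$Y$ by taking a nonzero matrix coefficient of the form $z^iw^j(z-w)^k$ in $F$.

Thus $V$ is the subalgebra of $W\otimes F$ fixed by the involution which is $-1$
on $W^{1/2}$ and on $\phi$. Moreover $W$ contains $M(1)$, with $J\in W^{1/2}$.
Since $V_0=\C\1$ and $V_{1/2}=0$, the algebra $W$ has no negative weights and
$W_0=\C\1$. Its unique maximal ideal is stable under the involution, and so is
zero because $V$ is simple. Lemma \ref{lattice} gives $V\cong V(n)^+$. \qed

\section{Unitarity and fusion rules}

This section concerns the Virasoro algebra with $c=1$. For real $\sigma$ let
$|\sigma\rangle$ be the highest weight vector of $L(1,\sigma^2)$. We call
$\sigma$ generic if $2\sigma\notin\Z$, in which case $L(1,\sigma^2)$ is a Verma
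module. Fusion rules are at most $1$, and they equal $1$ for three generic
modules. We also use the following fact (\cite{FF}; for $\sigma\in\Z$ see the
polynomial computed in \cite[Section 4]{DJ}):
\begin{equation}\label{fus}
\text{if $2\sigma\in\Z$ and $L(1,\sigma^2)$ occurs in
$L(1,p^2)\times L(1,q^2)$, then $p+q$ or $p-q$ is in $\half\Z$.}
\end{equation}

Let $\xi(x)$ denote the field of weight $\frac14$. It maps $L(1,\alpha^2)$ to
$L(1,(\alpha\pm\frac12)^2)$. We normalize each intertwining operator so that its
matrix element between highest weight vectors is a power of $z$, or of $-x$ in
the case of $\xi(x)$. Let $\alpha,\beta$ be generic, and let $\cY$ be of type
$\binom{L(1,\beta^2)}{L(1,\rho^2)\,L(1,\alpha^2)}$. The null vector at level $2$
gives \cite{BPZ}
$$\langle\beta|\cY(|\rho\rangle,1)\xi(x)|\alpha-\half\rangle
=(-x)^{\alpha-\frac12}(1-x)^\rho\,
{}_2F_1(\alpha+\beta+\rho,\alpha-\beta+\rho;2\alpha;x).$$
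By Gauss's connection formula, continuation along the negative axis gives
\begin{equation}\label{braid}
\cY(\cdot,z)\xi(x)\ \longrightarrow\
\sum_\pm\gamma_\rho(\alpha,\pm\beta)\,\xi(x)\cY_\pm(\cdot,z),\qquad
\gamma_\rho(\alpha,\beta)=\frac{\Gamma(2\alpha)\Gamma(2\beta)}
{\Gamma(\alpha+\beta+\rho)\Gamma(\alpha+\beta-\rho)},
\end{equation}
where $\cY_\pm$ takes values in $L(1,(\beta\mp\frac12)^2)$. This holds for all
matrix elements, since these are obtained from the highest one by the same
differential operators with rational coefficients on both sides. Note that
$\gamma_\rho$ is symmetric.

Fix a generic $p$, and write $\varphi(z)$ for a field of weight $p^2$. For
generic $q$ and $\sigma$ consider the block
$$B^q_\sigma(t)=\langle q|\varphi(1)\Pi_\sigma\varphi(t)|q\rangle
=t^{\sigma^2-p^2-q^2}(1+\cdots),$$
where $\Pi_\sigma$ marks the intermediate module $L(1,\sigma^2)$. Its
coefficients are squares of norms, so they are nonnegative. We also need the
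crossed block
$$C^q_\rho(t)=\sum_{k\geq0}(1-t)^{\rho^2-2p^2+k}\langle q|\cY(w_k,1)|q\rangle .$$
Here $w_k\in L(1,\rho^2)$ is the level $k$ component of $\varphi(-1)|p\rangle$,
scaled so that $w_0=|\rho\rangle$. We allow non-generic $\rho$ whenever the
intertwining operators exist. Both blocks depend on $q$, $\sigma$, $\rho$ only
through their squares.

Inserting $\xi(x)|q-\frac12\rangle$ in place of $|q\rangle$ in either block gives
a formal solution of the equation \cite{BPZ}
\begin{multline}\label{bpz}
f_{xx}+\Big(\frac1x+\frac1{x-1}\Big)f_x=\frac{t(t-1)}{x(x-1)(x-t)}f_t\\
+\Big(\frac{(q-\frac12)^2}{x^2}+\frac{p^2}{(x-t)^2}+\frac{p^2}{(x-1)^2}
+\frac{q-\frac12-2p^2}{x(x-1)}\Big)f.
\end{multline}
Because this equation has order two in $x$ and only order one in $t$, solutions
can be continued in $x$ without shrinking the domain of $t$.

\begin{lem}\label{pde}
Let $D\subset\C$ be open, and let $a,b,c$ be holomorphic on $\{|x|<R\}\times D$
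and zero at $x=0$. Let $\beta=0$ or $\beta\notin\Z$. Suppose that
$f=\sum_{k\geq0}g_k(t)x^k$, with $g_k$ holomorphic on $D$, is a formal solution of
$$x^2f_{xx}+\beta xf_x=axf_x+bf+cf_t.$$
Then $f$ converges on $\{|x|<R\}\times D$. It depends continuously on the
initial data, which are $g_0$, and also $g_1$ if $\beta=0$.
\end{lem}

\pf We have
$k(k-1+\beta)g_k=\sum_{j<k}(ja_{k-j}+b_{k-j}+c_{k-j}\partial_t)g_j$.
Fix $r<R$ and a compact set whose closed $\delta$-neighborhood lies in $D$. On
this neighborhood $a_i,b_i,c_i$ are $O(r^{-i})$. Iterating the recursion writes
$g_k$ as a sum over chains $k_0<k_1<\dots<k_m=k$, where $g_{k_0}$ is an initial
datum. Estimate each of the $m$ derivatives by Cauchy's inequality with radius
$\delta/m$. As $k_i\geq i$, a chain contributes at most the supremum of the data
times
$$r^{k_0-k}\prod_{i=1}^m\frac{C(k_i+m/\delta)}{k_i^2}
\leq r^{k_0-k}\frac{(C(1+1/\delta)m)^m}{m!^2}\leq r^{k_0-k}\frac{C_1^m}{m!}.$$
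There are at most $2k^m/m!$ chains of length $m$. So
$g_k=O(r^{-k}e^{2\sqrt{C_1k}})$ on the compact set, uniformly for bounded data.
\qed

\medskip
Let $\Omega=\{t:|t|<1,\ |1-t|<1\}$, and let $g$ be holomorphic on $\Omega$.
Equation (\ref{bpz}) has a unique solution
$f=(-x)^{q-1/2}(g(t)+O(x))$; this is the case $\beta=2q$ of the lemma. By the
case $\beta=0$, applied locally in $t$, we can continue $f$ along the negative
axis to $-2$ and then around the circle $|x|=2$. Let $f^\circ$ be the result of
one counterclockwise turn, and set
$$T_qg(t)=\frac{1}{4\pi\sin2\pi q}\int_{|x|=2}
(-x)^{\frac12-q}\big(f^\circ+e^{-2\pi iq}f\big)\frac{dx}x,$$
where the integral starts at $-2$. The operator $T_q$ is linear, commutes with
restriction to open subsets of $\Omega$, and is continuous for locally uniform
convergence. It is defined so that $T_qg=f_+(\infty)$ whenever
$f=(-x)^{q-1/2}f_++(-x)^{-q-1/2}f_-$ with $f_\pm$ holomorphic in
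$1<|x|\leq\infty$.

\begin{lem}\label{act}
Let $q$ and $\sigma$ be generic.

(1) If $C_\rho^q$ converges near $1$ and extends holomorphically to $\Omega$, then
$$T_qC^q_\rho=\gamma_\rho(q,q)\,C^{q-1/2}_\rho.$$

(2) If $B^q_\sigma$ converges for $|t|<1$, then
$$T_qB^q_\sigma=\gamma_p(q,\sigma)^2B^{q-1/2}_{\sigma-1/2}
+\gamma_p(q,-\sigma)^2B^{q-1/2}_{\sigma+1/2}.$$
In both cases a block which appears with nonzero coefficient again satisfies the
hypothesis.
\end{lem}

\pf (1) The solution with initial value $C^q_\rho$ is
$$f=\sum_k(1-t)^{\rho^2-2p^2+k}\langle q|\cY(w_k,1)\xi(x)|q-\half\rangle .$$
In (\ref{bpz}) the derivative $f_t$ comes with a factor $t-1$. So after removing
the leading power of $1-t$, Lemma \ref{pde} applies on a disc centered at $t=1$.
We may therefore continue $f$ term by term, and (\ref{braid}) gives the formula
near $t=1$. The left side is holomorphic on $\Omega$.

(2) Now $f=\langle q|\varphi(1)\Pi_\sigma\varphi(t)\xi(x)|q-\frac12\rangle$. In
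the variables $y=x/t$ and $t$, equation (\ref{bpz}) contains $\partial_t$ only
through $t\partial_t$, and its coefficients are holomorphic at $t=0$. By Lemma
\ref{pde}, $f$ is a power of $t$ times a function holomorphic in $|t|<\frac14$,
as $y$ moves along the negative axis to $-2$ and around $|y|=2$. So we may
continue it term by term in $t$. By (\ref{braid}),
$$f=\sum_\pm\gamma_p(q,\pm\sigma)f^\pm,\qquad
f^\pm=\langle q|\varphi(1)\Pi_\sigma\xi(x)\Pi_{\sigma\mp1/2}\varphi(t)
|q-\half\rangle .$$
The two terms have different monodromy around $|y|=2$, because $2\sigma\notin\Z$.
So each of them converges there separately. Up to powers of $x$ and $t$, each is
a power series in $x=ty$ and $t/x=1/y$. It therefore converges for $|x|<\frac12$
and $|t|<|x|/2$.

We return to the variables $x,t$, in which $f_t$ also comes with a factor $t$.
Apply Lemma \ref{pde} on a small disc centered at $t=0$, starting from
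$x=-\frac14$. We may again continue term by term in $t$. By (\ref{braid}), the
coefficient of $(-x)^{q-1/2}$ in $f^\pm$ at infinity is
$\gamma_p(\pm\sigma,q)B^{q-1/2}_{\sigma\mp1/2}$. This proves the formula for small
$t>0$.

The right side is a series in real powers of $t$ with nonnegative coefficients,
and the left side is holomorphic along $(0,1)$. By the Pringsheim--Landau
theorem the series converges for $|t|<1$. \qed

\medskip
We can now prove the fusion rule imposed by unitarity.

\begin{theorem}\label{triangle}
Let $W$ be a unitary vertex operator superalgebra. Let $\omega=\omega'+\omega''$,
where $\omega',\omega''$ are commuting Virasoro vectors fixed by $\theta$ and
$\omega'$ has central charge $1$. Let $a,b,d$ be highest weight vectors for both
Virasoro algebras, with $L'_0$-weights $p^2,q^2,\sigma^2$. Assume that $p$, $q$
and $p\pm q$ are generic. If $\langle d,Y(a,z)b\rangle\ne0$, then $\cos2\pi p$
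lies in the closed interval with endpoints $\cos2\pi(q+\sigma)$ and
$\cos2\pi(q-\sigma)$.
\end{theorem}

\pf We first expand one function in both kinds of blocks. Let $a^*=\pm\theta a$
be the vector for which $Y(a^*,1)$ is adjoint to $Y(a,1)$, and define $b^*$ in
the same way. Let $\nu_a,\nu_b$ be the $L_0''$-weights of $a,b$. A subscript
$\mu,\nu$ denotes the component on which $(L_0',L_0'')=(\mu,\nu)$. Put
\begin{align*}
\Phi(t,s)&=\sum_{\mu,\nu}\|(Y(a,1)b)_{\mu,\nu}\|^2\,
t^{\mu-p^2-q^2}s^{\nu-\nu_a-\nu_b},\\
\Psi(t,s)&=\sum_{\mu,\nu}\big\langle b,Y((Y(a,-1)a^*)_{\mu,\nu},1)b\big\rangle
(1-t)^{\mu-2p^2}(1-s)^{\nu-2\nu_a}.
\end{align*}
The series $\Phi(t,t)=\langle b,Y(a^*,1)Y(a,t)b\rangle$ converges for $0<t<1$.
Since $\mu,\nu\geq0$, the series $\Phi$ converges absolutely on
$\Omega\times\Omega$. By skew symmetry,
$\langle b,Y(u,1)b\rangle=\pm\langle Y(b^*,-1)b,u\rangle$ for homogeneous $u$.
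The Cauchy--Schwarz inequality then gives absolute convergence of $\Psi$ on
$\Omega\times\Omega$. This remains true after splitting its terms along an
orthogonal decomposition of $W$ into irreducible modules for the two Virasoro
algebras.

Put $a_k=(L''_{-1})^ka$. The relation
$[L_0'',Y(u,z)]=Y(L_0''u,z)+zY(L''_{-1}u,z)$ gives
\begin{align*}
(\partial_s^k\Phi)(t,t)&=\langle b,Y(a^*,1)Y(a_k,t)b\rangle,\\
(\partial_s^k\Psi)(t,t)&=\langle b,Y(Y(a_k,t-1)a^*,1)b\rangle .
\end{align*}
By locality and associativity these agree up to a sign independent of $k$. So
$\Phi=\pm\Psi$. Each irreducible summand of $W$ contributes a block in $t$ times
a series in $s$. Hence $g(t)=\Phi(t,\frac12)$ has two expansions,
\begin{equation}\label{two}
g=\sum_{\sigma'}c_{\sigma'}B^q_{\sigma'}=\sum_ic'_iC^q_{\rho_i},
\qquad c_{\sigma'}\geq0,\quad c_\sigma>0,
\end{equation}
both absolutely and locally uniformly convergent on $\Omega$. All $\rho_i$ are
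real, and all $\sigma'$ which occur are generic by (\ref{fus}).

Now consider the operator
$$A=\cos^22\pi q+(\sin^22\pi q)\,T_{1/2-q}T_q.$$
The reflection formula for $\Gamma$ gives
$$\gamma_\rho(q,q)\,\gamma_\rho(\half-q,\half-q)
=1-\frac{\sin^2\pi\rho}{\sin^22\pi q}.$$
So $AC^q_\rho=(\cos^2\pi\rho)\,C^q_\rho$ by Lemma \ref{act}(1). By continuity of
$A$ and the second expansion in (\ref{two}), the sequence $A^Ng(\frac12)$ is
bounded.

By Lemma \ref{act}(2), $AB^q_{\sigma'}$ is a combination of $B^q_{\sigma'}$ and
$B^q_{\sigma'\pm1}$ with nonnegative coefficients. To compute the diagonal
coefficient, put
$$\kappa=\gamma_p(q,\sigma)\,\gamma_p(\half-q,\half-\sigma)
=\frac{\cos2\pi p-\cos2\pi(q+\sigma)}{\cos2\pi(q-\sigma)-\cos2\pi(q+\sigma)}.$$
Changing the sign of $\sigma$ replaces $\kappa$ by $1-\kappa$. So the coefficient
of $B^q_\sigma$ in $AB^q_\sigma$ is
$$\alpha=\cos^22\pi q+(\kappa^2+(1-\kappa)^2)\sin^22\pi q
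=1-2\kappa(1-\kappa)\sin^22\pi q.$$
All the blocks $B$ are positive at $t=\frac12$. The first expansion in
(\ref{two}) therefore gives
$A^Ng(\frac12)\geq\alpha^Nc_\sigma B^q_\sigma(\frac12)$ for every $N$. Thus
$\alpha\leq1$, that is, $0\leq\kappa\leq1$. \qed

\medskip
We need only the case $\sigma=p$. There the conclusion reads
$|\cos2\pi p|\,(1-\cos2\pi q)\leq|\sin2\pi p\,\sin2\pi q|$, or
\begin{equation}\label{tan}
|\cos2\pi p\ \tan\pi q|\leq|\sin2\pi p|.
\end{equation}

\section{Highest weight vectors and reduction modulo a prime}

We return to the algebra $V$ of Section 3. The goal of this section is the
following result.

\begin{prop}\label{force}
Assume $P_4=0$. Let $n$ be a non-square and let $a\in P_n$ satisfy $(a,a)=1$.
For all but finitely many primes $\ell$ with $(\frac n\ell)=-1$, there is
$g\in P_{2\ell+1}$ such that $(G_{-1/2}g,Y(a,z)a)\ne0$.
\end{prop}

Define $x_k\in V_k$, for $k\in\frac12\Z$, by
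$$u(z)=Y(a,z)a=\sum_{k\in\Z}x_kz^{k-n},\qquad
v(z)=Y(G_{-1/2}a,z)a=\sum_{k\in\frac12+\Z}x_kz^{k-n-\frac12}.$$
Then $x_0=\pm\1$. For $m,r>0$ the commutator formula gives
\begin{equation}\label{ward}
\begin{aligned}
L_mu&=z^m\big(z\partial_z+\tfrac{(m+1)n}2\big)u,&G_ru&=z^{r+\frac12}v,\\
L_mv&=z^m\big(z\partial_z+\tfrac{(m+1)(n+1)}2\big)v,\quad&
G_rv&=z^{r-\frac12}\big(z\partial_z+(r+\half)n\big)u.
\end{aligned}
\end{equation}
Let $I$ be the set of $m$ such that $(P_m,x_{m/2})\ne0$. By (\ref{ward}), every
$x_k$ lies in $\bigoplus_{m\in I}P_m\otimes N_m$.

\begin{lem}\label{parity}
Let $g\in P_m$ with $(g,x_{m/2})\ne0$. Then $m\equiv0$ or $3\pmod4$. If $m$ is
odd, then $(G_{-1/2}g,u(z))\ne0$.
\end{lem}

\pf Skew symmetry reads $u(z)=(-1)^ne^{zL_{-1}}u(-z)$. So a Virasoro highest
weight vector which pairs nontrivially with $u(z)$ has even weight. If $m$ is
even, apply this to $g$. If $m$ is odd, apply it to $G_{-1/2}g$, for which
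$(G_{-1/2}g,u(z))=z\,(g,v(z))$. \qed

\medskip
Up to a sign and a power of $t$, the series $\sum(x_k,x_k)t^k$ over $\Z$ and over
$\frac12+\Z$ are four-point functions. Each is therefore a polynomial divided by
a power of $1-t$. So all $(x_k,x_k)$ lie in a finitely generated subring of $\C$,
in which only finitely many primes are invertible. Let $\ell\geq7$ be any other
prime with $(\frac n\ell)=-1$. Choose a valuation ring $\cO$ of $\C$ which
contains this subring and has $\ell$ in its maximal ideal $\mathfrak m$. It
contains all algebraic integers, and every integer prime to $\ell$ is a unit.

Let $\Lambda$ be the $\cO$-span of the vectors obtained from the $x_k$ by
applying the $L_{-m}$ and $G_{-r}$ with $m,r>0$. It is finitely generated in each
weight. By (\ref{ward}) it is stable under all $L_m$ and $G_r$, and
$(\Lambda,\Lambda)\subset\cO$. Let $\pi:V\to N_0$ be the orthogonal projection.

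\begin{lem}\label{pole}
The form takes values in $\cO$ on $\pi\Lambda$ in weights less than $\ell$, but
$(\pi x_{\ell+1/2},\pi x_{\ell+1/2})\notin\cO$.
\end{lem}

\pf The form on $N_0$ is non-degenerate, so the $\pi x_k$ are determined by
(\ref{ward}) and $x_0$. We compute them in $F^3$. Put $\lambda=\sqrt n$ and
$\sum_ks_k(\lambda)z^k=\exp(\lambda\sum_{m>0}J_{-m}z^m/m)$. For integers
$k\geq0$ put
$$\hat x_k=s_k(\lambda)\1,\qquad
\hat x_{k+1/2}=\lambda\sum_{i=0}^k\phi_{-i-1/2}\,s_{k-i}(\lambda)\1.$$
These are the coefficients of $Y(e^\lambda,z)e^{-\lambda}$ and
$Y(G_{-1/2}e^\lambda,z)e^{-\lambda}$, so they also satisfy (\ref{ward}). Hence
$\pi x_k=\pm\pi\hat x_k$, where on $F^3$ the map $\pi$ is the projection onto
$(F^3)^K=N_0$.

Let $\cF\subset F^3$ be the $\cO$-span of the monomials in the fermion modes. It
is stable under $J^a_m$, $L_m$ and $G_r$, and $(\cF,\cF)\subset\cO$. In weights at
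most $\ell+\frac12$, Proposition \ref{ns}(2) gives
$$\pi=\prod_{1\leq j\leq\sqrt{2\ell+1}}
\Big(1-\frac{\sum_a(J_0^a)^2}{j(j+1)}\Big).$$
So $\pi$ preserves $\cF$ in these weights. Since $\hat x_k\in\cF$ for $k<\ell$,
the first statement follows.

The only terms of $s_\ell(\lambda)$ with $\ell$ in the denominator are
$\lambda J_{-\ell}/\ell$ and $\lambda^\ell J_{-1}^\ell/\ell!$. Also
$s_\ell(1)\1\in\cF$, because by the boson--fermion correspondence it is a
coefficient of the product of the fermions $(\psi^1\pm i\psi^2)/\sqrt2$.
Subtracting $\lambda^\ell s_\ell(1)\1$ we obtain
$$s_\ell(\lambda)\1\equiv\frac{\lambda-\lambda^\ell}\ell J_{-\ell}\1\pmod\cF.$$
By Euler's criterion,
$\lambda(\lambda-\lambda^\ell)=n(1-n^{(\ell-1)/2})\equiv2n\pmod\ell$. Thus
$\ell\hat x_{\ell+1/2}\equiv2nJ^3_{-\ell}\psi^3_{-1/2}\1$ modulo $\ell\cF$, and
$$\ell\,\pi\hat x_{\ell+1/2}\equiv\frac{2n}3\,\eta\pmod{\ell\cF},\qquad
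\eta=\sum_aJ^a_{-\ell}\psi^a_{-1/2}\1.$$
From (\ref{cur}) we get $(\eta,\eta)=3\ell+6$. So
$\ell^2(\pi x_{\ell+1/2},\pi x_{\ell+1/2})\equiv8n^2/3$ modulo $\ell\cO$, which is
a unit. \qed

\medskip
Let $\bar M_m$ be the Verma module over the field $\cO/\mathfrak m$, graded so that
its highest weight vector has weight $m/2$. Let $\bar N_m$ be its graded
irreducible quotient. We consider graded modules with finite dimensional weight
spaces and no negative weights, on which $L_0$ acts by the weight modulo $\ell$.
The graded dimensions of the $\bar N_m$ are unitriangular. So the composition
factors of such a module are determined by its graded dimension.

\begin{lem}\label{link}
If $m\geq3$ and $\bar M_m$ has $\bar N_{2\ell}$ or $\bar N_{2\ell+1}$ as a
composition factor, then $m\in\{4,2\ell,2\ell+1\}$.
\end{lem}

\pf Only levels less than $\ell$ are involved, so the constants $d_k$ of
Proposition \ref{ns}(1) are units. Deform the highest weight by a formal
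parameter. In these levels, the sum of the graded dimensions of the proper terms
of the Jantzen filtration of $\bar M_m$ is then the sum of those of the
$\bar M_{m+rs}$. The latter sum is over $r\equiv s\pmod2$ with
$m\equiv(\frac{r-s}2)^2\pmod\ell$.

By induction there is a chain from $m$ to $2\ell$ or $2\ell+1$ whose steps
$m'\to m''$ satisfy
$$m'\geq3,\qquad m''=m'+rs,\qquad m''\equiv\Big(\frac{r+s}2\Big)^2\pmod\ell.$$
We examine the possible steps, using $rs\geq r+s-1$.

If $m''=2\ell$, then $r+s\geq2\ell$ and $m'\leq1$, which is excluded. If
$m''=2\ell+1$, then $r+s=2$, or $r+s=2\ell-2$, or $r+s\geq2\ell+2$. The first case
gives $m'=2\ell$. The second forces $\{r,s\}=\{1,2\ell-3\}$ and $m'=4$. The third
gives $m'\leq0$. Finally, $m''=4$ would need $r=s=1$ and $4\equiv1\pmod\ell$. So
the whole chain lies in $\{4,2\ell,2\ell+1\}$. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{force}: \,}
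Put $\Lambda'=(1-\pi)\Lambda$. By Lemma \ref{pole}, the form on $\Lambda'$ takes
values in $\cO$ in weights less than $\ell$, but not in weight $\ell+\frac12$. On
the submodule generated by the weights less than $\ell$, it takes values in $\cO$
by contravariance. So this submodule does not contain $\Lambda'_{\ell+1/2}$. By
Nakayama's lemma the same is true in $\Lambda'/\mathfrak m\Lambda'$. This module
therefore has $\bar N_{2\ell}$ or $\bar N_{2\ell+1}$ as a composition factor.

Each $\Lambda'_k$ is finitely generated and torsion free, hence free over $\cO$.
So $\Lambda'/\mathfrak m\Lambda'$ has the graded dimension of $\C\Lambda'$, which is
a direct sum of modules $N_m$ with $m\in I\setminus\{0\}$. Each $N_m$ has the
graded dimension of a quotient of $\bar M_m$. By Lemma \ref{parity} these $m$ are
at least $3$, so Lemma \ref{link} shows that $I$ contains $4$, $2\ell$ or
$2\ell+1$. The first is excluded by $P_4=0$ and the second by Lemma \ref{parity}.
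Thus $2\ell+1\in I$, and Lemma \ref{parity} provides $g$. \qed

\section{Classification at $c=\frac32$}

The main theorem of the paper is the following.

\begin{theorem}\label{mt}
A simple unitary $N=1$ vertex operator superalgebra $V$ of central charge
$\frac32$ is isomorphic to exactly one of
$$V(n)\ \ (1\leq n\leq\infty),\qquad V(n)^+\ \ (2\leq n\leq\infty),\qquad
(F^3)^H\ \ (H=A_4,\,S_4,\,A_5,\,SO(3)).$$
\end{theorem}

To apply Theorem \ref{triangle} we need a Virasoro vector of central charge $1$.
We obtain it by adding a fermion, a well known device (see \cite{BS} and
\cite{CMOY}). Let $W=V\otimes F$, let $\chi$ be the new fermion, and let
$\omega_W$ be the conformal vector of $W$. Put $\zeta=i\chi_{-1/2}\tau$.

\begin{lem}\label{split}
The vectors $\omega'=\frac12(\omega_W+\zeta)$ and
$\omega''=\frac12(\omega_W-\zeta)$ are commuting Virasoro vectors of central
charge $1$, fixed by $\theta$. For $g\in P_m$ with $m>0$, the vectors
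$$g\qquad\text{and}\qquad G_{-1/2}g+i\sqrt m\,\chi_{-1/2}g$$
are highest weight vectors for both. Their $L'_0$-weights are $m/4$ and
$(\sqrt m+1)^2/4$.
\end{lem}

\pf The vector $\zeta$ is a Virasoro highest weight vector of weight $2$.
Multiplying the operator products of $\chi$ and of $\tau$ gives
$\zeta_{(1)}\zeta=2\omega_W$, $\zeta_{(2)}\zeta=0$ and $\zeta_{(3)}\zeta=\1$. The
mode $\zeta_{(k+1)}=i\sum_r\chi_{k-r}G_r$ is adjoint to $\zeta_{(-k+1)}$. This
proves the first statement.

Both displayed vectors lie within $\frac12$ of the lowest weight of
$N_m\otimes F$, so they are killed by all positive Virasoro modes. Finally
$$\zeta_{(1)}g=0,\qquad\zeta_{(1)}G_{-1/2}g=im\chi_{-1/2}g,\qquad
\zeta_{(1)}(i\chi_{-1/2}g)=G_{-1/2}g.$$
So $\zeta_{(1)}$ has eigenvalues $0$ and $\sqrt m$ on the two vectors. \qed

\begin{lem}\label{spec}
If $P_n\ne0$ for some non-square $n$, then $P_4\ne0$.
\end{lem}

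\pf Suppose $P_4=0$, and choose $a\in P_n$ with $\theta a=a$ and $(a,a)=1$. Let
$\ell>n$ be a prime to which Proposition \ref{force} applies, and let
$g\in P_{2\ell+1}$ be the vector it provides. Put
$$b=G_{-1/2}g+i\sqrt{2\ell+1}\,\chi_{-1/2}g,\qquad p=\frac{\sqrt n}2,\qquad
q=\frac{\sqrt{2\ell+1}+1}2.$$
Since $Y(a,z)a$ has its coefficients in $V$, we have $(b,Y(a,z)a)\ne0$. By
invariance, $\langle a,Y(a,z)b\rangle\ne0$. The integers $n$ and $2\ell+1$ are
distinct non-squares, so $p$, $q$ and $p\pm q$ are irrational.

By Lemma \ref{split}, Theorem \ref{triangle} applies with $d=a$. Inequality
(\ref{tan}) becomes
$$\Big|\cot\frac{\pi\sqrt{2\ell+1}}2\Big|\leq|\tan\pi\sqrt n|.$$
The right side is finite and independent of $\ell$. The left side is unbounded by
Lemma \ref{primes}. This is a contradiction. \qed

\medskip
Theorem \ref{mt} now follows. If $P_4\ne0$, Proposition \ref{weight2} gives
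$V\cong V(n)$ or $V(n)^+$. We may omit $V(1)^+$: it is the fixed point algebra of
a rotation of order two on $F^3$, and so is isomorphic to $V(4)$. If $P_4=0$, then
$V$ equals its degenerate part by Lemma \ref{spec}. Proposition \ref{deg} gives
$V\cong(F^3)^H$ with $E_2^H=0$. Such an $H$ is not conjugate into $O(2)$, so it is
$A_4$, $S_4$, $A_5$ or $SO(3)$.

It remains to distinguish the algebras in the list. The $V(n)$ are those with
$V_{1/2}\ne0$, and the four exceptions are those with $P_4=0$. In each family,
$n/2$ is the first weight in which the dimension exceeds that of the member with
$n=\infty$. For $A_4$, $S_4$ and $A_5$ the least $j>0$ with $P_{j^2}\ne0$ is $3$,
$4$ and $6$ respectively, and for $SO(3)$ there is none. \qed

\begin{coro}
Let $V$ be as in Theorem \ref{mt}.

(1) Unless $V=N_0$, there is $j$ with $1\leq j\leq6$ such that $V$ contains the
degenerate module $N_{j^2}$.

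(2) Unless $V$ is $N_0$, $V(\infty)$ or $V(\infty)^+$, the even part of $V$ is
rational and $C_2$-cofinite.
\end{coro}

\pf Part (1) is read off from the list. In (2), the even part of $V$ is the fixed
point algebra of a finite group acting on the strongly rational even part of some
$V(n)$ with $n<\infty$. Such a fixed point algebra is strongly rational by
\cite[Theorem 1.4]{Ri}. \qed

\begin{remark}
Positivity is essential to the proof of Theorem \ref{triangle}, and we make no
claim about non-unitary algebras. Elsewhere in the classification, unitarity
serves only to provide complete reducibility and a non-degenerate invariant form.
\end{remark}

\end{document}
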